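# Universality of power for testing general hypotheses in high-dimensional regression

Claude

*Autonomous unpublished manuscript*

## Abstract

Sharp results on testing in high-dimensional regression are usually proved for one hypothesis at a time, and often only for Gaussian covariates. We show that, for every hypothesis at once, the covariate distribution matters only through its covariance. Consider the linear model with bounded signal-to-noise ratio, $n$ observations and $p\le n^{2-\delta}$ covariates. After whitening, let the covariates be log-concave, satisfy a Poincaré inequality, or have independent sub-exponential entries. Then every power function attainable under one such design is attainable under any other, uniformly over the parameter space, with $(1+o(1))n$ observations. We assume no sparsity, no structure of the null set and no normal approximation for marginals of the design. Hence minimax power, separation rates and sharp thresholds coincide with those of the Gaussian design. The exponent 2 cannot be improved: when $p/n^2\to\infty$, some hypotheses are consistently testable under a skewed design and untestable under the Gaussian one.

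*Keywords:* general hypothesis, linear model, universality, comparison of experiments, log-concave design, minimax testing

# 1 Introduction

We observe independent copies of $(x,y)$, where

$$y=x^\top\beta+\sigma\varepsilon,\qquad x\sim P,\quad \varepsilon\sim N(0,1), \tag{1.1}$$

and $\varepsilon$ is independent of $x\in\mathbb R^p$. We call $P$ the *design*. For a fixed $R\ge1$, the unknown $\theta=(\beta,\sigma)$ lies in

$$\Theta=\{(\beta,\sigma):\ |\beta|\le R,\ R^{-1}\le\sigma\le R\}.$$

For arbitrary sets $\Theta_0,\Theta_1\subset\Theta$, the problem is to test

$$H_0:\theta\in\Theta_0\quad\text{vs}\quad H_1:\theta\in\Theta_1. \tag{1.2}$$

Zhu and Bradic (2017) proposed testing an arbitrary null set in high dimensions, and were motivated by three examples.

**Example 1.1 (Sparsity).** The null states that $\beta$ has at most $s$ nonzero entries.

**Example 1.2 (Signal strength).** The null states that every nonzero entry of $\beta$ has magnitude at least $r$.

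**Example 1.3 (Quadratic forms).** The null states that $|M\beta|\le r$ for a given matrix $M$.

Their test allows sub-Gaussian designs. It requires $\beta$ to have $o(n^{1/4}/\sqrt{\log p})$ nonzero entries, and it detects sup-norm deviations larger than $n^{-1/4}$. They left optimal power open and observed that it is difficult even for particular null sets. The optimality results obtained since then rely heavily on Gaussian covariates, for which likelihoods can be integrated exactly. This raises a basic question. Is the best possible power for (1.2) a property of the hypotheses, or does it depend on the shape of $P$?

We answer this for a large class of designs. When $p\le n^{2-\delta}$, the whole set of attainable power functions is asymptotically the same for all of them. When $p/n^2\to\infty$, it is not. In the first regime, every Gaussian lower bound is therefore a lower bound for each design in the class, and every Gaussian test has an equally powerful counterpart.

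## 1.1 Related Work

Javanmard and Lee (2020) test general hypotheses by debiasing under sparsity. Optimality has been studied problem by problem:

- for signal detection by Ingster, Tsybakov and Verzelen (2010) and Arias-Castro, Candès and Plan (2011), who allow some non-Gaussian designs;
- for linear functionals by Cai and Guo (2017) and Xie and Huang (2026);
- for sparsity by Carpentier and Verzelen (2021).

The design can matter a great deal. Chen, De and Servedio (2020) showed that, for non-Gaussian i.i.d. covariates, sparsity can be tested with a sample size that does not depend on $p$. For Gaussian covariates this is impossible.

The closest work concerns universality. Korada and Montanari (2011) treat normalized free energies for designs with independent entries. Han and Shen (2023) treat regularized estimators. Dependent covariates have been handled under block structure (Lahiry and Sur, 2024), or under an assumed central limit theorem for the marginals of the design (Montanari and Saeed, 2022). Yaakoubi et al. (2026) describe how universality of empirical risk minimization can fail without that assumption. The survey of Maleki et al. (2026) lists going beyond Gaussian designs among the open directions.

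These results concern particular procedures, or log-likelihoods up to an error $o(n)$. The power of a test depends on a log-likelihood ratio up to an error $o(1)$, and we must control all tests and all priors. To our knowledge, no general result at this precision was available, even for independent entries.

The proof draws on several known ideas:

- Lindeberg's replacement method, as used by Korada and Montanari (2011).
- An auxiliary Gaussian observation that decorrelates the posterior (Eldan, 2020; El Alaoui and Montanari, 2022).
- The approximate normality of a new measurement given earlier ones, used for Gaussian designs by Reeves and Pfister (2016).
- The cumulant expansion of Barbour (1986).
- Appell polynomials for general measures, which also appear in recent work on the Kannan–Lovász–Simonovits conjecture (Balasubramanian and Kasiviswanathan, 2026).

## 1.2 Notations and organization of the paper

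We write $|\cdot|$ for the Euclidean norm of a vector and the Hilbert–Schmidt norm of a tensor, and $\|X\|_q=(\mathbb E|X|^q)^{1/q}$. A standard Gaussian vector is denoted by $\mathsf g$.

Constants $C,c>0$ depend only on $R$, on the numbers $a_0,\delta$ introduced below, and on fixed orders of moments and derivatives. The symbol $\mathsf L$ denotes a factor bounded by $C(\log n)^C$. All three may change from line to line, and $n$ is taken large. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-A})$ for every fixed $A$, uniformly in all other choices.

Section 2 states the results, Section 3 describes the method, and Section 4 discusses the scope. All proofs are in the Supplementary Materials.

# 2 Universality of the power function

## 2.1 Assumptions

Fix $a_0,\delta>0$. We compare two designs $P$ and $Q$.

**Assumption 1.** *Each design has mean zero and identity covariance. With $K=(\log n)^{a_0}$, each satisfies one of the following:*

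*(D1) $\operatorname{Var}F(x)\le K\,\mathbb E|\nabla F(x)|^2$ for all locally Lipschitz $F$;*

*(D2) the coordinates are independent and have sub-exponential norm at most $K$.*

**Assumption 2.** *Either (i) $p\le n^{2-\delta}$, or (ii) $p\le n^{a_0}$ and both designs satisfy (D2) with $\mathbb Ex_j^3=0$ for all $j$.*

With $a_0\ge2$, condition (D1) holds for every isotropic log-concave law (Klartag, 2023). Condition (D2) includes discrete covariates. Any known nonsingular covariance $\Sigma$ is covered by passing to $\Sigma^{-1/2}x$ and $\Sigma^{1/2}\beta$, with no condition on its eigenvalues.

## 2.2 Theoretical properties

**Theorem 1.** *For every $\epsilon>0$ there is $n_0=n_0(R,a_0,\delta,\epsilon)$ with the following property. Let $n\ge n_0$ and $n'=\lceil(1+\epsilon)n\rceil$, and let Assumptions 1 and 2 hold.*

*(i) For every test $\psi$ based on $n$ observations with design $Q$, there is a test $\psi'$ based on $n'$ observations with design $P$ such that*

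$$\sup_{\theta\in\Theta}\big|\mathbb E^P_\theta\psi'-\mathbb E^Q_\theta\psi\big|\le\epsilon .$$

*(ii) Let $H$ map $\Theta$ into the unit ball of $\mathbb R^d$, for any $d$. For every estimator $\hat H$ based on $n$ observations with design $Q$, there is an estimator $\hat H'$ based on $n'$ observations with design $P$ such that*

$$\mathbb E^P_\theta|\hat H'-H(\theta)|^2\le\mathbb E^Q_\theta|\hat H-H(\theta)|^2+\epsilon\quad\text{for all }\theta\in\Theta .$$

The assumptions are symmetric in $P$ and $Q$. Part (i) therefore says that the two experiments are asymptotically equivalent for testing, in the sense of Torgersen (1991), up to a factor $1+o(1)$ in sample size.

Let $\operatorname{Pow}_P(n,\alpha)$ be the supremum of $\inf_{\Theta_1}\mathbb E^P_\theta\psi$ over tests of level $\alpha$ on $\Theta_0$. Let $\mathcal N=N(0,\mathbb I_p)$.

**Corollary 1.** *Fix $\alpha,\epsilon\in(0,1)$, and let $P$ and $\mathcal N$ satisfy Assumptions 1 and 2. For all large $n$, simultaneously for all $\Theta_0,\Theta_1\subset\Theta$,*

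$$\operatorname{Pow}_{\mathcal N}(\lfloor(1-\epsilon)n\rfloor,\alpha)-\epsilon\ \le\ \operatorname{Pow}_P(n,\alpha)\ \le\ \operatorname{Pow}_{\mathcal N}(\lceil(1+\epsilon)n\rceil,\alpha)+\epsilon .$$

**Examples 1.1–1.3 (continued).** Take any of these nulls and any alternative, sparse or dense, separated in any metric. Corollary 1 identifies the minimax power with its Gaussian value. This includes the leading constant in the sample size at a sharp threshold. In Example 1.1, the advantage of non-Gaussian covariates found by Chen, De and Servedio disappears once $n\ge p^{1/2+\delta}$.

*Remark* 1. Part (ii) with $H=\beta/R$ shows that Bayes and minimax estimation risks are universal. For instance, take i.i.d. priors of bounded support. The replica formula for the minimum mean squared error (Reeves and Pfister, 2016) then holds for every isotropic log-concave design, at continuity points in $n/p$.

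## 2.3 Sharpness of the assumptions

**Theorem 2.** *Let $p/n^2\to\infty$, and let $P$ have i.i.d. centered standard exponential coordinates. There are $\Theta_0,\Theta_1\subset\{|\beta|=1,\sigma=1\}$ such that:*

*(i) under $P$, some test based on $n$ observations has both error probabilities tending to zero uniformly;*

*(ii) under $\mathcal N$, for every fixed $M$, the sum of the two maximal error probabilities of any test based on $Mn$ observations is at least $1-o(1)$.*

*Remark* 2. Assumption 1 cannot be replaced by sub-Gaussianity. Let $x$ equal $0$ or $\sqrt2\,\mathsf g$ with equal probabilities, and take $p=\lceil3n/4\rceil$, $\sigma=1$, $R=4$. With $1.1n$ observations, more than a quarter of the dimensions are unobserved with high probability. The minimax squared error for $\beta$ is then at least $4-o(1)$. Under $\mathcal N$, least squares attains $3+o(1)$ with $n$ observations.

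# 3 A comparison methodology

From now on, a *prior* is a finitely supported joint law of $(H,\theta)$, where $\theta\in\Theta$ and $H$ is a vector with $|H|\le1$. Let $V_P(n)$ be the minimum mean squared error for $H$ given $n$ observations with design $P$.

**Proposition 1.** *Under Assumptions 1 and 2 there is $c>0$ such that, for all large $n$ and every prior,*

$$V_P\big(n+\lceil n^{1-c}\rceil\big)\le V_Q(n)+n^{-c}.$$

Theorem 1 follows from this by duality. To prove the proposition we exchange observations one at a time. Each exchange may cost only $o(1/n)$, which is less than the typical contribution of a single observation.

**Step 1: Add a weak Gaussian observation of the parameter.** Its precision is $o(n)$, and at the end we pay for it with $o(n)$ extra observations. The design may be far from Gaussian in some directions, but the Gaussian observation resolves all of them. What remains of $\beta$ after centering has small cumulants.

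**Step 2: Evaluate one observation.** Suppose two posterior draws are nearly orthogonal after centering. Then one new observation reduces the posterior variance of $H$ by approximately

$$\frac{|\operatorname{Cov}(H,\beta)|^2}{\ell_0}+\frac{|\operatorname{Cov}(H,\ell)|^2}{2\ell_0^2},$$

where $\ell$ is the prediction error of the center and $\ell_0$ estimates it. This expression does not involve the design. The cumulants of the residual add an error of order $p/n^3$ per observation, which explains the threshold $p=n^2$.

**Step 3: Avoid phase transitions.** Step 2 does not apply where the posterior jumps, and $H$ may be learned exactly at such a jump. We first show that the log-likelihood is universal to leading order. We then split the prior into classes that the data can identify. For each class we choose a range of auxiliary precision that is free of large jumps throughout the exchange.

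# 4 Conclusion and discussion

For $p\le n^{2-\delta}$, the Gaussian design determines what can be tested under every design in Assumption 1, and the exponent 2 is sharp.

The test $\psi'$ comes from a minimax theorem. It may depend on $P$, and we do not claim that it can be computed efficiently. When $P$ or its covariance is unknown, the lower bounds still transfer, but attainability is not settled here. For skewed designs, the range between $n^{2-\delta}$ and $n^2$ also remains open. So do unbounded signal-to-noise ratios and generalized linear models.

# Supplementary Materials

Appendix A derives the results of Section 2 from Proposition 1, which is proved in Appendix B. Appendix C proves the lemmas stated there. Appendix D lists the standard results (T1)–(T5) that we use.

## A Proof of results in Section 2

**Proof of Theorem 1.** We may assume $\epsilon\le1$.

For (ii), estimators with values in the unit ball form a weak-\* compact convex set. On this set the risk is convex and lower semicontinuous. By (T5), it suffices to compare Bayes risks for finitely supported priors, and Proposition 1 does this.

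For (i), take finitely supported laws $\pi_0,\pi_1$ on $\Theta$. For $a\in[0,1]$, let $H=1$ with probability $a$, let $H=0$ otherwise, and draw $\theta\sim\pi_H$. Write $V^a_P(m)$ and $B^a_P(m)$ for the minimum mean squared error and the Bayes probability of error with $m$ observations.

Let $\eta$ be the posterior probability of $H=1$ when $a=1/2$. With expectations taken under $a=1/2$,

$$V^a_P(m)=\mathbb E\,v_a(\eta),\qquad v_a(\eta)=\frac{4a(1-a)\eta(1-\eta)}{1+(2a-1)(2\eta-1)},$$

$$B^a_P(m)=2\,\mathbb E\min\{a\eta,(1-a)(1-\eta)\}.$$

Differentiating $v_a/(a(1-a))$ at $a=1/2$ shows that the closed span of the $v_a$ contains $\eta(1-\eta)(2\eta-1)^r$ for every $r\ge0$. The span is therefore dense among continuous functions on $[0,1]$ that vanish at both endpoints.

The functions $2\min\{a\eta,(1-a)(1-\eta)\}$, $a\in[0,1]$, form a compact family. Hence there is a finite set $\mathcal A\subset(0,1)$ such that each of them is uniformly within $\epsilon/4$ of a combination of $(v_a)_{a\in\mathcal A}$. The set $\mathcal A$ and a bound on the coefficients depend only on $\epsilon$.

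Put $m_0=n$ and $m_{l+1}=m_l+\lceil m_l^{1-c}\rceil$. The number of these sample sizes below $n'$ tends to infinity, and $V_Q^a$ is monotone and bounded. So for some $l$ with $m_{l+2}\le n'$,

$$\sum_{a\in\mathcal A}\big(V^a_Q(m_l)-V^a_Q(m_{l+2})\big)=o(1),$$

uniformly in $\pi_0,\pi_1$. Proposition 1, used in both directions, gives

$$V^a_Q(m_{l+2})-n^{-c}\le V^a_P(m_{l+1})\le V^a_Q(m_l)+n^{-c}.$$

Thus $V_P^a(m_{l+1})-V_Q^a(m_l)=o(1)$ on $\mathcal A$. It follows that, for all $a\in[0,1]$,

$$B^a_P(n')\le B^a_P(m_{l+1})\le B^a_Q(m_l)+\epsilon\le B^a_Q(n)+\epsilon .$$

Every finitely supported signed measure of norm one has the form $\lambda=a\pi_1-(1-a)\pi_0$. For such $\lambda$,

$$\max_{\psi'}\int\mathbb E^P_\theta\psi'\,d\lambda=a-B_P^a(n').$$

Hence $\min_{\psi'}\int(\mathbb E^Q_\theta\psi-\mathbb E^P_\theta\psi')\,d\lambda\le\epsilon$ for all $\lambda$ of norm at most one. Exchanging the minimum and the supremum over $\lambda$ by (T5) proves (i). □

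**Proof of Corollary 1.** Apply Theorem 1(i) with a much smaller $\epsilon'$, and multiply $\psi'$ by $\alpha/(\alpha+\epsilon')$. This restores the level and costs at most $\epsilon'+\epsilon'/\alpha$ in power. □

**Proof of Theorem 2.** Let $\omega=\min\{\sqrt{\log(p/n^2)},\sqrt n\}$ and $s=\lceil n/\omega\rceil$. Let $\Theta_1$ consist of the vectors $\beta=s^{-1/2}\mathbf 1_S$, with $S$ a set of size $s$. Let $\Theta_0$ consist of their negatives.

Under $P$ we have $\mathbb Ey^3=\pm2s^{-1/2}$ and $\mathbb Ey^6\le C$. The sign of $\sum_iy_i^3$ therefore errs with probability at most $Cs/n\to0$.

Under $\mathcal N$, let $L_\beta$ be the likelihood ratio of one observation with respect to $\mathcal N\otimes N(0,2)$. A Gaussian integral gives $\mathbb E L_\beta L_{\beta'}=(1-\beta^\top\beta'/2)^{-1}$. For the uniform prior on either hypothesis, the $\chi^2$ divergence from this common reference satisfies

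$$1+\chi^2\le\mathbb E\exp\big(Mn\,\#(S\cap S')/s\big)\le\exp\big(s^2e^{M\omega}/p\big)\le\exp\big(e^{M\omega-\omega^2}\big)\to1.$$

The second inequality is the binomial bound on the hypergeometric moment generating function. The two mixtures are thus at total variation distance $o(1)$. □

## B Proof of Proposition 1

### B.1 Set-up and four lemmas

For a design, put $\mathcal K(z)=\log\mathbb E\exp(x^\top z)$, which is finite near zero. Define the cumulant tensors and the Appell polynomials by

$$T_s=\nabla^s\mathcal K(0),\qquad A_l(x)=\nabla_z^l\exp\big(x^\top z-\mathcal K(z)\big)\big|_{z=0}.$$

For $s\ge3$, define the seminorm

$$\|a\|_{(s)}=\sup_{|a_2|,\dots,|a_s|\le1}|T_s(a,a_2,\dots,a_s)|.$$

Tensors and functions may take values in a Euclidean space of any dimension.

**Lemma 1 (The design).** *For fixed $k,l,s,q$:*

*(a) $\|\langle A_l(x),B\rangle\|_q\le\mathsf L|B|$ for every tensor $B$. Moreover, for smooth $F$,*

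$$\Big\|F-\sum_{l=0}^k\frac1{l!}\langle A_l,\mathbb E\nabla^lF\rangle\Big\|_q\le\mathsf L\sqrt p\,\sup_x|\nabla^{k+1}F(x)| .$$

*(b) $T_{l+1}=\mathbb E[x\otimes A_l(x)]$, $\ |T_s(a,\cdot)|\le\mathsf L|a|$, and $|T_s|\le\mathsf L\sqrt p$.*

*(c) For $s\ge3$, $\big\|\|\mathsf g\|_{(s)}\big\|_q\le\mathsf L$.*

Put $\vartheta=(\beta,\sigma^2+|\beta|^2)$. The auxiliary observation is $Z_t=t\vartheta+W_t$, where $W$ is an independent Brownian motion in $\mathbb R^{p+1}$. Let $V_P(n,t)$ be the minimum mean squared error for $H$ when $Z$ is also observed up to time $t$.

Given a collection of regression observations, let $\mathcal F_t$ be generated by them and by $Z$ up to time $t$. Write $\mu_t$ for the posterior, and $\mathbb E_t$, $\operatorname{Cov}_t$ for posterior moments. Set

$$m_t=\mathbb E_t\vartheta,\qquad u_t=\operatorname{Cov}_t(H,\vartheta),\qquad d\widetilde W_t=dZ_t-m_t\,dt .$$

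**Lemma 2 (The auxiliary observation).** *Let $t_0<t_1$.*

*(a) Let $\Psi$ be a bounded function of $(H,\theta)$, possibly depending on $\mathcal F_{t_0}$. Then $d\,\mathbb E_t\Psi=\operatorname{Cov}_t(\Psi,\vartheta)\,d\widetilde W_t$ for $t\ge t_0$, and*

$$\int_{t_0}^{t_1}\mathbb E|\operatorname{Cov}_t(\Psi,\vartheta)|^2dt\le\mathbb E|\mathbb E_{t_1}\Psi|^2 .$$

*(b) Let $\|\cdot\|_*$ be a seminorm chosen using $\mathcal F_{t_0}$ and independent randomness. Conditionally on these,*

$$\big\|\|\vartheta-m_{t_1}\|_*\big\|_q\le2(t_1-t_0)^{-1/2}\big\|\|\mathsf g\|_*\big\|_q .$$

The next lemma evaluates one observation. Let $\mu$ be a prior, let $|\beta_0|\le R$, and let $\ell_0\in[R^{-2},5R^2]$. Put

$$b=\beta-\beta_0,\quad \ell=\sigma^2+|b|^2,\quad e=y-x^\top\beta_0,\quad\kappa_2=\ell-\ell_0,\quad\kappa_s=T_s(b,\dots,b)\ \ (s\ge3).$$

Note that $\ell$ is an affine function of $\vartheta$ with bounded gradient.

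Let $\phi$ be the $N(0,\ell_0)$ density, and let $f(x,e)$ be the predictive density of $e$ given $x$. Define the *gain*

$$G=\mathbb E\big|\mathbb E[H\mid x,y]-\mathbb EH\big|^2 .$$

Write $u=\operatorname{Cov}_\mu(H,\vartheta)$ and $\Gamma=\operatorname{Cov}_\mu(\beta)$.

**Lemma 3 (One observation).** *Fix $c\in(0,1)$ and an integer $k$ with $pn^{-ck}\le n^{-30}$. Let $n^{-1}\le\gamma\le n^{-c}$ and $0<\zeta\le\gamma$. Suppose that, for independent draws $b,b'$ from $\mu$,*

$$\mathbb P(|b^\top b'|>\gamma^2)\le n^{-2k-5},\qquad\mathbb P\Big(\max_{2\le s\le k+1}|\kappa_s|>\zeta\Big)\le n^{-2k-5}. \tag{B.1}$$

*(a) If $l\le k+2$ and $\omega$ is a vector-valued function of $(H,\theta)$ with $|\omega|\le1$, then $|\mathbb E_\mu[\omega\otimes b^{\otimes l}]|\le2\gamma^l$.*

*(b) With predictive probability at least $1-n^{-2}$, $\ |f(x,e)/\phi(e)-1|\le\sqrt\gamma$.*

*(c) We have $|\sqrt G-\sqrt{G_*}|\le\mathsf L(\sqrt\gamma\,|u|+\mathcal E)$, where*

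$$G_*=\frac{|\operatorname{Cov}(H,\beta)|^2}{\ell_0}+\frac{|\operatorname{Cov}(H,\ell)|^2}{2\ell_0^2}\le C|u|^2,$$

$$\mathcal E=\sum_{l=2}^k|\operatorname{Cov}(H,b^{\otimes l})|+\sum_{s=3}^{k+1}|\operatorname{Cov}(H,\kappa_s)|+\zeta\big(\gamma^2+|\Gamma|^{1/2}+\zeta\big)+n^{-1}.$$

For $1\le j\le n$, let $D_j$ consist of $j-1$ observations with design $P$ and $n-j$ observations with design $Q$. Let $\phi_\sigma$ be the $N(0,\sigma^2)$ density. For a prior $\pi$, the log marginal likelihood is

$$\Lambda_{j,t}=\log\int\prod_{(x,y)\in D_j}\phi_{\sigma'}(y-x^\top\beta')\,\exp\big(Z_t^\top\vartheta'-t|\vartheta'|^2/2\big)\,d\pi(\theta').$$

Put $\lambda_\theta(j,t)=\mathbb E_\theta\Lambda_{j,t}$ and $\tau=1/200$.

**Lemma 4 (The log-likelihood).** *For every prior $\pi$:*

*(a) For $t\le n$ and every $\theta$, we have $|\lambda_\theta(j,t)|\le\mathsf Ln$. Under $\mathbb P_\theta$, $\ \|\Lambda_{j,t}-\lambda_\theta(j,t)\|_q\le\mathsf L\sqrt n$.*

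*(b) Outside a set of $\theta$ of prior probability at most $\mathsf Ln^{-1/400}$,*

$$\max_j\,\sup_{t\le n}|\lambda_\theta(j,t)-\lambda_\theta(n,t)|\le n^{1-\tau}.$$

### B.2 Regular priors

Set

$$N=\lceil n^{\min(\tau,\delta)/10}\rceil,\qquad w=nN^{-9/8},\qquad t_*=Nw,\qquad I_i=[iw,(i+1)w].$$

Call a prior *regular* if there are deterministic numbers $\lambda_0,\dots,\lambda_N$ such that $|\Lambda_{j,iw}-\lambda_i|\le4n^{1-\tau}$ w.o.p., for all $i$ and $j$.

**Lemma 5.** *For regular priors, $V_P(n,t_*)\le V_Q(n,0)+\mathsf LN^{-1/8}$.*

**Proof of Lemma 5.** For each $j$ we use the filtration generated by $D_j$ and $Z$. We usually suppress $j$ in the notation.

**Step 1: Choice of the window.** By Itô's formula,

$$d\Lambda_{j,t}=\tfrac12|m_t|^2dt+m_t^\top d\widetilde W_t .$$

Put $X_i=w^{-1}\int_{I_i}|m_t|^2dt$. Since $n^{1-\tau}/w\le CN^{-8}$, regularity gives

$$X_i=2(\lambda_{i+1}-\lambda_i)/w+O(N^{-2})\quad\text{w.o.p.}$$

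Let $\rho_i$ be the expectation of $X_i$ for $j=1$. The sequence $\rho_i$ is bounded and nondecreasing. For every $j$ we have $|X_i-\rho_i|\le CN^{-2}$ w.o.p.

Lemma 2(a) also gives $\int_0^{t_*}\mathbb E|u_t|^2dt\le1$. By averaging, there is $i\in[1,N-6]$ such that

$$\rho_{i+5}-\rho_i\le\frac CN,\qquad\frac1n\sum_{j=1}^n\Delta_j\le\frac CN,\qquad\text{where }\Delta_j=\int_{I_{i+2}\cup I_{i+3}}\mathbb E|u_t|^2dt. \tag{B.2}$$

**Step 2: The posterior mean is nearly constant.** Let $\bar m=w^{-1}\int_{I_i}m_t\,dt$, so that $|\bar m|^2\le X_i$. Express $\int_{I_i}m_t^\top dZ_t$ first through $W$ and then through $\widetilde W$. Comparing the two gives $\|\bar m^\top\vartheta-X_i\|_q\le Cw^{-1/2}$.

Fix $t\in[(i+1)w,(i+5)w]$. Taking conditional expectations, we get w.o.p.

$$\bar m^\top m_t\ge\rho_i-CN^{-2},\qquad|m_t|^2\le\mathbb E_tX_{i+5}\le\rho_{i+5}+CN^{-2}.$$

Expanding the square and using (B.2),

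$$|m_t-\bar m|^2\le C/N\quad\text{w.o.p.} \tag{B.3}$$

**Step 3: Verification of (B.1).** Let $\beta_0$ be the first $p$ coordinates of $\bar m$. Put $t_0=(i+2)w$ and $\ell_0=\mathbb E_{t_0}\ell$.

Since $i\ge1$, Lemma 2(b), Lemma 1(c) and Minkowski's inequality give, for both designs,

$$\big\|\|b\|_{(s)}\big\|_q\le\mathsf Lw^{-1/2}. \tag{B.4}$$

Lemma 2(b) on $I_{i+1}$ gives $\|\kappa_2\|_q\le Cw^{-1/2}$. Also $|\kappa_s|\le C\|b\|_{(s)}$ for $s\ge3$. So every $|\kappa_s|$ is at most $\zeta=N^{1/10}w^{-1/2}$ w.o.p.

Now let $t\in I_{i+2}\cup I_{i+3}$ and $t'=(i+5)w$. Take two conditionally independent draws from $\mu_t$, and continue $Z$ independently from each of them up to time $t'$. Apply Lemma 2(b) to the first draw in the direction $b'$. Then apply it to the second draw in the direction $\mathbb E_{t'}b$. This gives

$$\big\|b^\top b'-(\mathbb E_{t'}b)^\top(\mathbb E'_{t'}b')\big\|_q\le Cw^{-1/2}.$$

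By (B.3), $|b^\top b'|\le\gamma^2$ w.o.p., where $\gamma=CN^{-1/2}$.

Markov's inequality now shows that $\mu_t$ satisfies (B.1) w.o.p., for both designs and a fixed $k$. All quantities below are bounded by $\mathsf L$. The exceptional event therefore contributes negligibly, and we omit it.

**Step 4: The cumulant terms of $\mathcal E$.** Suppose Assumption 2(i) holds. The increment of $Z$ over $I_{i+1}$ provides $\hat b=b+w^{-1/2}\mathsf g$, with $\mathsf g$ independent of $b$. The estimator

$$\hat\kappa_s=\mathbb E_{\mathsf g'}\,T_s\big((\hat b+\mathrm i\,w^{-1/2}\mathsf g')^{\otimes s}\big)$$

is $\mathcal F_{t_0}$-measurable, and it is unbiased for $\kappa_s$ given $b$. Orthogonality of Hermite polynomials gives

$$\mathbb E(\hat\kappa_s-\kappa_s)^2=\sum_{r=1}^s\binom sr^2\frac{r!}{w^r}\,\mathbb E|T_s(b^{\otimes(s-r)},\cdot)|^2\le\mathsf L\big(w^{-2}+pw^{-3}\big).$$

Here we used (B.4) for $r=1$ and Lemma 1(b) for $r\ge2$.

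Suppose instead that Assumption 2(ii) holds. Then the tensors $T_s$ are diagonal and $\kappa_3=0$. For $s\ge4$ we have $|\kappa_s|\le\mathsf L\max_rb_r^2$. Lemma 2(b), applied with the maximum norm, gives $\mathbb E\kappa_s^2\le\mathsf Lw^{-2}$.

In both cases we use $|\operatorname{Cov}_t(H,\kappa_s)|^2\le\operatorname{Var}_t\kappa_s$. In the first case we also use $p/w^2\le n^{-\delta}N^{9/4}$. We obtain

$$\int_{I_{i+2}}\mathbb E|\operatorname{Cov}_t(H,\kappa_s)|^2dt\le\mathsf LN^{-7}. \tag{B.5}$$

**Step 5: The tensor terms of $\mathcal E$.** Let $\Psi=b^{\otimes l}$ with $1\le l<k$. Put

$$U_t=\operatorname{Cov}_t(H,\Psi),\qquad M_t=\operatorname{Cov}_t(\Psi,\vartheta),$$

$$\Xi_t=\mathbb E_t\big[(H-\mathbb E_tH)\otimes(\Psi-\mathbb E_t\Psi)\otimes(\vartheta-m_t)\big].$$

Lemma 2(a) and Itô's formula give $dU_t=\Xi_t\,d\widetilde W_t-u_tM_t^\top dt$. Hence, for $t_1\in I_{i+3}$,

$$\int_{t_0}^{t_1}\mathbb E|\Xi_t|^2dt\le\mathbb E|U_{t_1}|^2+2\int_{t_0}^{t_1}\mathbb E\,|U_t||u_t||M_t|\,dt .$$

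Choose $t_1$ with $\mathbb E|u_{t_1}|^2\le1/w$. By Lemma 3(a), both $|U_t|$ and $|\mathbb E_t\Psi|$ are at most $C\gamma^l$. This gives $\mathbb E|U_{t_1}|^2\le C\gamma^4$ when $l\ge2$. When $l=1$, the same bound follows from $|U_t|\le|u_t|$.

Lemma 2(a) gives $\int_{t_0}^{t_1}\mathbb E|M_t|^2dt\le C\gamma^2$. By Cauchy–Schwarz,

$$\int_{t_0}^{t_1}\mathbb E|\Xi_t|^2dt\le C\big(\gamma^4+\gamma^2\sqrt{\Delta_j}\big).$$

Centering $\Psi$ and $b$ shows that

$$|\operatorname{Cov}_t(H,\Psi\otimes b)|\le|\Xi_t|+C\gamma|U_t|+C\gamma|u_t| .$$

Since $\Delta_j\le1$, induction on $l$ yields, for $2\le l\le k$,

$$\int_{I_{i+2}}\mathbb E|\operatorname{Cov}_t(H,b^{\otimes l})|^2dt\le C\big(\gamma^4+\gamma^2\sqrt{\Delta_j}\big). \tag{B.6}$$

**Step 6: Summing the exchanges.** Lemma 2(a) gives $\int\mathbb E|\Gamma_t|^2dt\le C$, so $\int_{I_{i+2}}\mathbb E|\Gamma_t|\,dt\le C\sqrt w$. Also $w\zeta^2\gamma^4\le CN^{-9/5}$. Combining these with (B.2), (B.5) and (B.6), we have for both designs

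$$\frac1n\sum_j\int_{I_{i+2}}\mathbb E\,\mathcal E^2\,dt\le\mathsf LN^{-3/2}.$$

Let $G_P$ and $G_Q$ be the gains at $\mu_t$, and let $\mathcal E$ now denote the sum of the two error terms. The quantity $G_*$ is the same for both designs. Lemma 3(c) therefore gives

$$|G_P-G_Q|\le\mathsf L(\sqrt\gamma\,|u_t|+\mathcal E)(|u_t|+\mathcal E).$$

By (B.2) and Cauchy–Schwarz,

$$\frac1n\sum_j\int_{I_{i+2}}\mathbb E|G_P-G_Q|\,dt\le\mathsf LN^{-5/4}.$$

Telescoping over $j$ gives $V_P(n,t)-V_Q(n,t)=\sum_j\mathbb E(G_Q-G_P)$. The average of this difference over $t\in I_{i+2}$ is at most $(n/w)\,\mathsf LN^{-5/4}=\mathsf LN^{-1/8}$. Both errors decrease in $t$, so the lemma follows. □

### B.3 Completion of the proof

**Step 1: Reduction to regular priors.** Classify $\theta$ by the vector

$$\big(\lfloor n^{\tau-1}\lambda_\theta(n,iw)+U\rfloor\big)_{0\le i\le N}.$$

By averaging, we can choose the shift $U\in[0,1]$ so that some argument lies within $n^{-1/4}$ of an integer with prior probability at most $2(N+1)n^{-1/4}$.

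Replace $\lambda_\theta(n,iw)$ by the observable $\Lambda_{n,iw}$. By Lemma 4(a), this recovers the class with probability $1-O(n^{-1/5})$. It uses only observations with design $P$ and the process $Z$ up to time $t_*$.

There are at most $n^{N+1}$ classes. Remove the exceptional set of Lemma 4(b). Then discard each class whose remaining mass is below $n^{-N-2}$. The total mass lost is at most $\mathsf Ln^{-1/400}$.

Let $\mathcal S$ be a remaining class, and let $\Lambda^{\mathcal S}$ be the log-likelihood for the prior $\pi(\cdot\mid\mathcal S)$. Then

$$\Lambda^{\mathcal S}-\Lambda\le(N+2)\log n .$$

The functions $\exp\Lambda$ and $\exp\Lambda^{\mathcal S}$ are densities with respect to a common measure. Hence, under the conditional prior,

$$\mathbb P(\Lambda-\Lambda^{\mathcal S}>z)\le\exp(-z).$$

Together with Lemma 4, these bounds show that every $\pi(\cdot\mid\mathcal S)$ is regular.

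Now estimate the class and use its Bayes estimator. By Lemma 5,

$$V_P(n,t_*)\le\sum_{\mathcal S}\pi(\mathcal S)V_P^{\mathcal S}(n,t_*)+n^{-c}\le\sum_{\mathcal S}\pi(\mathcal S)V_Q^{\mathcal S}(n,0)+2n^{-c}\le V_Q(n,0)+2n^{-c}. \tag{B.7}$$

**Step 2: Removal of the auxiliary observation.** The statistic $Y=(xy,y^2)$ is unbiased for $\vartheta$. Lemma 1(a) gives $\mathbb E_\theta(a^\top Y)^2\le K_0|a|^2$, with $1\le K_0\le\mathsf L$.

Fix a posterior and a coordinate $H_r$ of $H$, and put $a=\operatorname{Cov}(H_r,\vartheta)$. Then $\operatorname{Cov}(H_r,a^\top Y)=|a|^2$. Regressing $H_r$ on $a^\top Y$ and summing over $r$ shows that $G_P\ge|u|^2/K_0$ at every posterior.

Let $\bar V(\nu,t)=\mathbb E\,V_P(n+\operatorname{Poisson}(\nu),t)$. Using Lemma 2(a),

$$\partial_\nu\bar V=-\mathbb EG_P\le-K_0^{-1}\,\mathbb E|u_t|^2=K_0^{-1}\partial_t\bar V .$$

So $\bar V(K_0s,t_*-s)$ is nonincreasing in $s$, and $\bar V(K_0t_*,0)\le V_P(n,t_*)$. Chebyshev's inequality for the Poisson variable gives

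$$V_P\big(n+\lceil2K_0t_*\rceil,0\big)\le V_P(n,t_*)+1/t_* .$$

Finally, $K_0t_*\le\mathsf LnN^{-1/8}$. Combining this with (B.7) and decreasing $c$ proves Proposition 1. □

## C Proofs of Lemmas

**Proof of Lemma 1.** We first claim that, for $k\ge0$,

$$\|F-\mathbb EF\|_q\le\mathsf L\Big(\sum_{l=1}^k\|\nabla^lF\|_{2q}+\sqrt p\,\sup|\nabla^{k+1}F|\Big). \tag{C.1}$$

Under (D1), apply (T1) to the scalar function $|F-\mathbb EF|$. Bound its mean by applying the Poincaré inequality to each component of $F$.

Under (D2), use (T2) and the Efron–Stein inequality in the same way. Expand the effect of resampling coordinate $r$ by Taylor's formula to order $k$. The claim follows because $\sum_r|\partial_r^lF|^2\le|\nabla^lF|^2$, and every fixed moment of $\max_r|x_r|$ is at most $\mathsf L$.

Applying (C.1) to the derivatives of $F$, by induction on $k$, gives

$$\|F\|_q\le\mathsf L\Big(\sum_{l=0}^k|\mathbb E\nabla^lF|+\sqrt p\,\sup|\nabla^{k+1}F|\Big). \tag{C.2}$$

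(a) We have $\mathbb E\nabla_x^r\exp(x^\top z-\mathcal K(z))=z^{\otimes r}$. Therefore $\mathbb E\nabla^r\langle A_l,B\rangle=l!\,B\,\mathbf 1\{r=l\}$ for symmetric $B$. Apply (C.2) to $\langle A_l,B\rangle$, and then to the remainder of the expansion.

(b) Differentiating $\mathbb E[x\exp(x^\top z-\mathcal K(z))]=\nabla\mathcal K(z)$ gives the identity. Cauchy–Schwarz and part (a) then give $|T_s(a,B)|\le\mathsf L|a||B|$. Both bounds follow.

(c) Differentiate, $s-2$ times at zero, the identity

$$\mathbb E\big[(xx^\top-\mathbb I_p)\exp(x^\top z-\mathcal K(z))\big]=\nabla^2\mathcal K(z)-\mathbb I_p+\nabla\mathcal K(z)\nabla\mathcal K(z)^\top .$$

Contract the result with a matrix $M$ and a tensor $B$. By (C.2), the left side is at most $\mathsf L|M||B|$. The last term on the right becomes a sum of tensor products of two operators bounded in (b). Hence $|T_s(M,B)|\le\mathsf L|M||B|$.

Write $T_s(\mathsf g,\cdot)=\sum_r\mathsf g_rM_r$, where the $M_r$ are $p\times p^{s-2}$ matrices. Part (b) gives $\|\sum_rM_rM_r^\top\|_{\rm op}\le\mathsf L$. The bound just proved gives $\|\sum_rM_r^\top M_r\|_{\rm op}\le\mathsf L$.

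Since $\|\mathsf g\|_{(s)}\le\|\sum_r\mathsf g_rM_r\|_{\rm op}$, (T3) bounds its mean by $\mathsf L$. Gaussian concentration bounds the higher moments. □

**Proof of Lemma 2.** Part (a) follows from (T4) and the Itô isometry.

For (b), put $\hat\vartheta=(Z_{t_1}-Z_{t_0})/(t_1-t_0)$. Conditionally, $\hat\vartheta-\vartheta$ is distributed as $(t_1-t_0)^{-1/2}\mathsf g$. The claim follows from

$$\|\vartheta-m_{t_1}\|_*\le\|\vartheta-\hat\vartheta\|_*+\mathbb E_{t_1}\|\vartheta-\hat\vartheta\|_* .\qquad\square$$

**Proof of Lemma 3.** For (a), use two independent draws and (B.1):

$$|\mathbb E_\mu[\omega\otimes b^{\otimes l}]|^2\le\mathbb E|b^\top b'|^l\le\gamma^{2l}+Cn^{-2k-5}\le4\gamma^{2l}.$$

**Step 1: The law of the residual.** Define

$$\chi_b(\xi)=\mathbb E_x\exp(\mathrm i\xi x^\top b),\qquad\Pi_b(\xi)=\sum_{s=2}^{k+1}T_s(b^{\otimes s})\frac{(\mathrm i\xi)^s}{s!},\qquad r_b=\chi_b'-\Pi_b'\chi_b .$$

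Fix $|\xi|\le\log n$ and a complex weight $\omega(b)$ of modulus one. Apply the expansion of Lemma 1(a) to

$$F(x)=\mathbb E_\mu[\omega\,b\exp(\mathrm i\xi x^\top b)].$$

Part (a) bounds $\sup|\nabla^{k+1}F|$ by $\mathsf L\gamma^{k+2}$. Take the inner product of the expansion with $x$, take expectations, and use Lemma 1(b). The result is

$$|\mathbb E_\mu[\omega\,r_b(\xi)]|\le\mathsf Lp\gamma^{k+2}.$$

Choosing $\omega$ to cancel the phase of $r_b(\xi)$ gives $\mathbb E_\mu|r_b(\xi)|\le\mathsf Ln^{-30}$.

Call $\theta$ *good* if $\int_{|\xi|\le\log n}|r_b|\le n^{-14}$ and $|\kappa_s|\le\zeta$ for all $2\le s\le k+1$. The remaining $\theta$ have mass $O(n^{-14})$.

For good $\theta$ and $|\xi|\le\log n$, we have $\Pi_b(\xi)=-|b|^2\xi^2/2+o(1)$. Solving the linear differential equation for $\chi_b$ gives $\chi_b=\exp\Pi_b+O(n^{-14})$.

Let $\varphi_\theta$ be the density of $e$ under $\theta$. On this range of $\xi$, its characteristic function is

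$$\exp(-\ell_0\xi^2/2)\,\exp\Big(\sum_{s=2}^{k+1}\kappa_s\frac{(\mathrm i\xi)^s}{s!}\Big)+O(n^{-14}).$$

Expand the second exponential to order $k$. The remainder is at most $\mathsf L\zeta^{k+1}\le\mathsf Ln^{-30}$. Frequencies above $\log n$ contribute less than any power of $1/n$, because $\sigma\ge1/R$. Fourier inversion gives, for good $\theta$, all $l\le k$ and all $e$,

$$\varphi_\theta^{(l)}(e)=\phi^{(l)}(e)+\sum_{s=2}^{k+1}\frac{(-1)^s\kappa_s}{s!}\phi^{(l+s)}(e)+O\big(\zeta^2(1+|e|)^C\phi(e)+n^{-13}\big). \tag{C.3}$$

Put $J=\{e:\phi(e)\ge n^{-3}\}$. On $J$ we have $|e|\le C\sqrt{\log n}$. Use (C.3) for $|e|\le n$ and a fourth moment bound for $|e|>n$. This shows that $e\notin J$ has predictive probability at most $\mathsf Ln^{-3}$.

**Step 2: Expansion in $x$.** For $h=1$ or $h=H-\mathbb E_\mu H$, let

$$f_h(x,e)=\mathbb E_\mu[h\,\phi_\sigma(e-x^\top b)],$$

so that $f=f_1$. Part (a) gives $\sup|\nabla_x^{k+1}f_h|\le C\gamma^{k+1}$. By Lemma 1(a), for each $e$,

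$$f_h(x,e)=\sum_{l=0}^k\frac{(-1)^l}{l!}\big\langle A_l(x),\ \mathbb E_\mu[h\otimes b^{\otimes l}\varphi_\theta^{(l)}(e)]\big\rangle+O_{L^q(P)}(n^{-29}). \tag{C.4}$$

Fix $e\in J$, divide by $\phi(e)$, and insert (C.3). The parameters that are not good, together with the absolute remainders, contribute $O(n^{-9})$.

Take $h=1$. The term $l=0$ is $1+O(\mathsf L\gamma)$. By part (a) and Lemma 1(a), the other terms are $O(\mathsf L\gamma)$ in $L^q(P)$. Markov's inequality with a large fixed $q$ gives

$$P\big(x:|f(x,e)/\phi(e)-1|>\sqrt\gamma\big)\le n^{-4}\qquad(e\in J).$$

Let $\Omega=\{(x,e):e\in J,\ |f/\phi-1|\le\sqrt\gamma\}$. Since $f\le C$, the complement of $\Omega$ has probability at most $\mathsf Ln^{-3}$. This holds both under the predictive law and under $P\otimes\phi$. In particular, (b) holds.

**Step 3: The gain.** Take $h=H-\mathbb E_\mu H$. The terms $l=0$ and $l=1$ of (C.4), divided by $\phi(e)$, contain

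$$S(x,e)=\frac{e^2-\ell_0}{2\ell_0^2}\operatorname{Cov}(H,\ell)+\frac e{\ell_0}\operatorname{Cov}(H,\beta)\,x .$$

The squared norm of $S$ in $L^2(P\otimes\phi)$ is exactly $G_*$. Up to factors $\mathsf L$ and errors $O(n^{-9})$, the remaining terms are as follows.

- For $l=0$, they are $\operatorname{Cov}(H,\kappa_s)$ with $s\ge3$, and $O(\zeta^2)$.
- For $l\ge2$, they are $\operatorname{Cov}(H,b^{\otimes l})$ and, by part (a), $O(\zeta\gamma^2)$.
- For $l=1$, they are $O(\zeta^2)$ and $\mathbb E_\mu[h\kappa_s\otimes b]$ with $s\ge2$.

To bound the last of these, write $b=\mathbb E_\mu b+b^\circ$, where $|\mathbb E_\mu b|\le2\gamma$. For $|\omega|\le1$ we have

$$|\mathbb E_\mu[\omega\otimes b^\circ]|^2\le\mathbb E|b^{\circ\top}b^{\circ\prime}|\le|\Gamma| .$$

Hence

$$|\mathbb E_\mu[h\kappa_s\otimes b]|\le2\gamma|\operatorname{Cov}(H,\kappa_s)|+2\zeta|\Gamma|^{1/2}+O(n^{-13}).$$

Also $|\operatorname{Cov}(H,\kappa_2)|\le C|u|$. Altogether,

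$$\|f_h/\phi-S\|_{L^2(P)}\le\mathsf L(\gamma|u|+\mathcal E)\qquad(e\in J).$$

Now $G=\mathbb E_x\int|f_h|^2/f\,de$. Since $|f_h|\le2f$, the complement of $\Omega$ contributes at most $4n^{-2}$ to $G$. On $\Omega$, replacing $f$ by $\phi$ changes the integrand by a factor $1+O(\sqrt\gamma)$. Finally, a fourth moment bound gives

$$\|S\mathbf 1_{\Omega^c}\|_{L^2(P\otimes\phi)}\le\mathsf L|u|n^{-1/2}\le\mathsf L\sqrt\gamma\,|u| .$$

These estimates prove (c). □

**Proof of Lemma 4.** (a) Adding one observation to any data changes the log-likelihood by $\log f$, where $f$ is the predictive density under the current posterior $\mu$. By Jensen's inequality,

$$-C\Big(1+\int(y-x^\top\beta')^2d\mu(\theta')\Big)\le\log f\le C .$$

So $\|\log f\|_q\le\mathsf L$ under every $\theta$. The Doob martingale over the observations therefore has increments bounded by $\mathsf L$ in $L^q$.

As a function of $W_t/\sqrt t$, the log-likelihood is $C\sqrt t$-Lipschitz. Burkholder's inequality and Gaussian concentration give the fluctuation bound. Moreover,

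$$\partial_t\lambda_\theta=\mathbb E_\theta\big[m_t^\top\vartheta-|m_t|^2/2\big]$$

is bounded. Thus $\lambda_\theta$ is $C$-Lipschitz in $t$, and $|\lambda_\theta|\le\mathsf Ln$.

(b) Fix $j<n$. Use the posterior given $Z$ and the $n-2$ observations common to $D_j$ and $D_{j+1}$.

Call $t\in[\sqrt n,n]$ *typical* if $\mathbb E|m_{t+\sqrt n}-m_t|^2\le n^{-1/4}$. The integral of the left side over $[0,n]$ is at most $C\sqrt n$. So the other times in $[0,n]$ have measure $O(n^{3/4})$. Fix a typical $t$ and put $\eta=n^{-1/16}$.

We trim the posterior. Suppose that for some unit vector $a$, the set $\{a^\top(\vartheta-m_t)>\eta\}$ has remaining $\mu_t$-mass above $\exp(-\log^2n)$. Remove that set and repeat.

The process uses at most $\exp(\log^2n)$ vectors $a_r$. Apply Lemma 2(b) on $[t,t+\sqrt n]$ with the seminorm $\max_r|a_r^\top\cdot|$. This gives

$$\eta\,\mu_t(\text{removed})\le\mathbb E_t\max_r|a_r^\top(\vartheta-m_t)|\le\mathbb E_t|m_{t+\sqrt n}-m_t|+\mathsf Ln^{-1/4}.$$

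Take $\beta_0=\mathbb E_t\beta$ and $\ell_0=\mathbb E_t\ell$. Let $k$ be as in Lemma 3 with $c=1/40$. Also remove every $\theta$ for which $\|b\|_{(s)}>\eta$ for some $3\le s\le k+1$ and either design. By Lemmas 1(c) and 2(b), the expected mass of these $\theta$ is at most $\mathsf Ln^{-1/4}/\eta$.

The remaining set $\mathcal S$ satisfies $\mathbb E\mu_t(\mathcal S^c)\le Cn^{-1/16}$. When $\mu_t(\mathcal S)\ge1/2$, the law $\mu_t(\cdot\mid\mathcal S)$ satisfies (B.1) with $\gamma=\zeta=n^{-1/40}$. Indeed, the trimming controls $b^\top b'$ for each fixed $b'$, and it controls the affine function $\kappa_2$. The seminorms control the other $\kappa_s$.

Add one observation with either design. Let $\varrho$ and $\varrho'$ be the posterior masses of $\mathcal S^c$ before and after doing so. Let $f_{\mathcal S}$ be the predictive density under $\mu_t(\cdot\mid\mathcal S)$. Then

$$f=f_{\mathcal S}\,\frac{1-\varrho}{1-\varrho'},\qquad\mathbb E\varrho'=\mathbb E\varrho\le Cn^{-1/16}.$$

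With probability $1-O(n^{-1/32})$, we have $\theta\in\mathcal S$ and $\varrho,\varrho'\le n^{-1/32}$. Lemma 3(b) then shows that, with probability of the same order,

$$|\log f-\log\phi(e)|\le Cn^{-1/80}.$$

Both logarithms are bounded by $\mathsf L$ in $L^2$. Hence $\mathbb E|\log f-\log\phi(e)|\le\mathsf Ln^{-1/80}$.

The conditional mean

$$\mathbb E[\log\phi(e)\mid\theta,\mathcal F_t]=-\tfrac12\log(2\pi\ell_0)-\ell/(2\ell_0)$$

is the same for the two designs. Therefore $\int|\lambda_\theta(j+1,t)-\lambda_\theta(j,t)|\,d\pi$ is at most $\mathsf Ln^{-1/80}$ for typical $t$. It is at most $\mathsf L$ for all $t$. Summing over $j$,

$$\int\!\!\int_0^n\max_j|\lambda_\theta(j,t)-\lambda_\theta(n,t)|\,dt\,d\pi\le\mathsf Ln^{2-1/80}.$$

The integrand is $C$-Lipschitz in $t$. If it exceeds $n^{1-\tau}$ anywhere, its integral over $t$ is at least $cn^{2-2\tau}$. Markov's inequality proves (b). □

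## D Technical tools

**(T1)** A Poincaré inequality with constant $K$ implies exponential tails for Lipschitz functions. It also implies $\|F-\mathbb EF\|_q\le C_q\sqrt K\,\|\nabla F\|_q$ for real $F$ and $q\ge2$ (Aida and Stroock, 1994; Milman, 2009).

**(T2)** Let $F$ be a real function of independent variables, and let $F^{(r)}$ be its value after resampling the $r$th variable. With $\mathbb E'$ averaging over the new copy,

$$\|F-\mathbb EF\|_q\le C_q\Big\|\Big(\sum_r\mathbb E'(F-F^{(r)})^2\Big)^{1/2}\Big\|_q$$

for $q\ge2$ (Boucheron, Bousquet, Lugosi and Massart, 2005).

**(T3)** For $d_1\times d_2$ matrices $M_r$, we have $\mathbb E\|\sum_r\mathsf g_rM_r\|_{\rm op}\le\sqrt{2v\log(d_1+d_2)}$. Here $v$ is the larger of $\|\sum_rM_rM_r^\top\|_{\rm op}$ and $\|\sum_rM_r^\top M_r\|_{\rm op}$ (Tropp, 2015, Theorem 4.1.1).

**(T4)** The process $\widetilde W$ is an $\mathcal F_t$-Brownian motion, and $d\mu_t(H,\theta)=\mu_t(H,\theta)(\vartheta-m_t)^\top d\widetilde W_t$ (Liptser and Shiryaev, 2001).

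**(T5)** Let a function be convex and lower semicontinuous in a variable ranging over a compact convex set. Let it be concave and upper semicontinuous in a second variable ranging over a convex set. Then its min-sup equals its sup-min (Sion, 1958).
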